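\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Property (T) in the rank metric]{Property (T) in the rank metric for lattices in semisimple Lie groups}
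\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that irreducible lattices in semisimple real Lie groups with property (T), such as $SL_n(\ZZ)$ for $n\ge3$, have a linear form of property (T) over every field. In any representation, a subspace that each generator moves by at most $r$ dimensions is within $Cr$ dimensions of an invariant subspace, where $C$ depends only on the lattice and its generators. It follows that all irreducible representations of these lattices are dimension expanders in every characteristic, that the lattices have no analogue of Verma modules, and that they are not pointwise strictly stable in the rank metric over any field. The proof rests on a fixed point theorem for Euclidean buildings whose constant does not depend on the building.
\end{abstract}

\maketitle

\section{Introduction}

Kazhdan's property (T) says that an almost invariant vector in a unitary representation is close to an invariant one. Stability problems in the rank metric lead to the same question for subspaces, with the error measured by dimension instead of by a norm. Applying property (T) to orthogonal projections gives a partial answer.

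\begin{thm*}[Lubotzky--Zelmanov 2008 \cite{LZ}]
Let $\Gamma$ be a group with property (T) and $S$ a finite generating set. There is $\eps>0$ such that, in every irreducible unitary representation of $\Gamma$ on $\CC^n$, every subspace $W$ with $\dim W\le n/2$ satisfies
\begin{equation}\label{eq:exp}
\dim\Big(W+\sum_{s\in S}sW\Big)\ge(1+\eps)\dim W .
\end{equation}
\end{thm*}

Families of operators satisfying \eqref{eq:exp} are called \emph{dimension expanders}. Wigderson suggested that irreducible representations of groups with expanding Cayley graphs should give dimension expanders, see \cite{DS,LZ}. The argument of \cite{LZ} needs an invariant inner product, so it applies neither in positive characteristic nor to non-unitary complex representations.

\medskip

For subspaces $W,W'$ of a vector space put
\[
\dist(W,W')=\dim\big((W+W')/(W\cap W')\big)\in[0,\infty].
\]
Let $\Gamma$ be a group with a finite symmetric generating set $S$. We say that $\Gamma$ has \emph{linear property (T)} if there is a constant $C$ such that for every field $F$, every $F\Gamma$-module $V$ and every subspace $W\le V$, there is an invariant subspace $U\le V$ with
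\begin{equation}\label{eq:T}
\dist(U,W)\le C\,\max_{s\in S}\dist(W,sW).
\end{equation}
Neither $V$ nor $W$ is assumed to be finite dimensional.

Property (T) does not imply linear property (T). The group $SL_3(\ZZ[t])$ has property (T) \cite{ShICM}. It acts on $F[t]^3$ with no nonzero finite dimensional submodule, while the generators move the space of polynomials of degree less than $m$ by a distance independent of $m$. In characteristic $p$ the same example applies to the higher rank lattice $SL_3(\FF_p[t])$. Our main result is that lattices in \emph{real} Lie groups behave differently.

Throughout the paper, $G$ is a nontrivial connected linear semisimple real Lie group without compact factors that has property (T). The last condition means that no simple factor is locally isomorphic to $SO(n,1)$ or $SU(n,1)$. We fix an irreducible lattice $\Gamma\le G$, uniform or not, and a finite symmetric generating set $S$ of $\Gamma$.

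\begin{thm}\label{thm:main}
The lattice $\Gamma$ has linear property (T).
\end{thm}

This covers $SL_n(\ZZ)$ for $n\ge3$, all other lattices in simple groups of real rank at least two, and the lattices in $Sp(n,1)$ ($n\ge2$) and $F_4^{-20}$. From now on $C$ denotes the constant in \eqref{eq:T}.

\begin{cor}\label{cor:exp}
Let $F$ be any field and $\eps=1/(2C)$.
\begin{enumerate}
\item In every irreducible $F\Gamma$-module $V$, inequality \eqref{eq:exp} holds for all finite dimensional subspaces $W$ with $\dim W\le\frac12\dim V$.
\item Every finitely generated infinite dimensional $F\Gamma$-module has exponential growth, of rate at least $1+\eps$. In particular, so does every infinite dimensional quotient of the algebra $F\Gamma$.
\end{enumerate}
\end{cor}

For example, for fixed $n\ge3$ the elementary generators form a dimension expander in every irreducible representation of every group $SL_n(\ZZ/m\ZZ)$ over every field, with a single $\eps$. This confirms Wigderson's suggestion for the finite quotients of $\Gamma$.

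\medskip

Our second result concerns stability in the normalized rank metric $\frac1n\rank(A-B)$ on $GL_n(F)$, see \cite{AP,EG,BBG,Ba}. A finitely presented group is \emph{pointwise stable} if matrices that almost satisfy its relations are close to the images of the generators under a representation. In \emph{uniform} stability, both the hypothesis and the conclusion concern all elements of the group. Stability is \emph{strict} if the dimension must be kept, and \emph{flexible} if it may change. In the flexible case matrices are padded with zeros, which we indicate by a hat.

Bachner \cite{Ba} and Bauer, Blachar and Greenfeld \cite{BBG} showed that semisimple Lie algebras are not flexibly stable. The counterexamples in \cite{Ba} are compressions of Verma modules, which have polynomial growth, to almost invariant subspaces. Bachner also proved that higher rank lattices are not uniformly strictly stable over $\CC$, and asked whether his compressed Verma modules have counterparts for the groups \cite[Section 3.3]{Ba}. The first part of the next theorem shows that for $\Gamma$, compression never gives a counterexample to flexible stability, even pointwise. The last part extends Bachner's instability theorem, for the lattices considered here, to pointwise stability and to all fields.

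\begin{thm}\label{thm:stab}
Let $F$ be any field.
\begin{enumerate}
\item\label{it:comp} Let $\rho$ be a representation of $\Gamma$ on a space $V\supseteq F^n$ of any dimension. Let $\ph:S\to M_n(F)$ satisfy $\rank(\ph(s)-\rho(s)|_{F^n})\le r$ for all $s\in S$. Then there is a representation $\psi:\Gamma\to GL_m(F)$, with $n\le m\le n+2Cr$, such that
\[
\rank\big(\widehat{\ph(s)}-\widehat{\psi(s)}\big)\le(2C+1)r\qquad\forall s\in S.
\]
\item\label{it:rig} Let $\psi_1,\psi_2:\Gamma\to GL_n(F)$ be representations such that $\rank(\psi_1(s)-\psi_2(s))\le r$ for all $s\in S$. Then
\[
\rank(\psi_1(\gamma)-\psi_2(\gamma))\le 2Cr\qquad\forall\gamma\in\Gamma.
\]
If moreover $\psi_1$ is irreducible and $2Cr<n$, then $\psi_1\cong\psi_2$.
\item\label{it:inst} For arbitrarily large $n$ there is a map $\ph:\Gamma\to GL_n(F)$ with
\[
\rank\big(\ph(\gamma_1\gamma_2)-\ph(\gamma_1)\ph(\gamma_2)\big)\le9\qquad\forall\gamma_1,\gamma_2\in\Gamma,
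\]
such that every representation $\psi:\Gamma\to GL_n(F)$ satisfies $\rank(\ph(s)-\psi(s))\ge\frac{n}{2C}-3$ for some $s\in S$. In particular, $\Gamma$ is not pointwise strictly stable over $F$.
\end{enumerate}
\end{thm}

We do not determine whether $\Gamma$ is pointwise \emph{flexibly} stable, see Section \ref{sub:remarks}.

\medskip

Theorem \ref{thm:main} is deduced from a geometric statement. Call a complete CAT(0) space a \emph{limit of buildings} if it has a directed family of closed convex subsets with dense union, each isometric to a closed convex subset of a complete Euclidean building. The dimensions of these buildings need not be bounded.

\begin{thm}\label{thm:fix}
There is a constant $C_0=C_0(\Gamma,S)$ with the following property. If $\Gamma$ acts by isometries on a limit of buildings $Y$ and $y\in Y$, then there is a fixed point $z\in Y$ with
\[
d(y,z)\le C_0\max_{s\in S}d(y,sy).
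\]
\end{thm}

Hilbert spaces are limits of buildings, and for them Theorem \ref{thm:fix} is property (T). Pansu \cite{Pa} derived this case from Matsushima's formula \cite{Ma}. For a single building, the theorem is a quantitative form of the non-archimedean superrigidity of Margulis, Gromov--Schoen \cite{GS} and Breiner--Dees--Mese \cite{BDM}. The new point is that the constant does not depend on the building. In our application the buildings consist of filtrations of vector spaces. They have a fixed point for trivial reasons, so only the estimate matters.

The proof uses the harmonic map methods of \cite{Co,GS,MSY,JY}. We extend an equivariant map from the symmetric space $X$ harmonically to a cylinder $X\times[0,T]$. Away from a set of codimension two, a harmonic map into a building takes values locally in a Euclidean space, where Matsushima's formula holds with constants independent of the dimension. The resulting inequality shows that some slice of the cylinder has at most a quarter of the original energy, and we iterate.

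There are several related results. Explicit dimension expanders over all fields were constructed by Bourgain and Yehudayoff \cite{BY}, by a method that does not concern irreducible representations. Subspaces that are almost invariant under \emph{all} elements of a group are studied by Kazhdan and Polishchuk \cite{KP}, following Wagner. Becker and Lubotzky \cite{BL} deduced instability in permutations and in the Hilbert--Schmidt norm from property (T) by removing one dimension, and Theorem \ref{thm:stab}(\ref{it:inst}) is the rank version of their argument. Replacing subspaces by a CAT(0) space of filtrations is a familiar step in invariant theory, and is used for rank problems by Hamada and Hirai \cite{HH}.

\section{Preliminaries and first observations}

\subsection{Subspaces and filtrations}\label{sub:filt}

Let $E$ be a vector space of dimension $N<\infty$. A basis $e_1,\dots,e_N$ and real \emph{weights} $a_1,\dots,a_N$ define a filtration $E^t=\operatorname{span}\{e_i: a_i\ge t\}$, $t\in\RR$. Any two such filtrations can be defined using a common basis. If their weights in this basis are $(a_i)$ and $(b_i)$, their distance is $\big(\sum_i(a_i-b_i)^2\big)^{1/2}$. The resulting metric space $\mathcal B(E)$ is the product of a line with the Euclidean cone over the spherical building of $E$. It is a complete Euclidean building, and in particular CAT(0), and its apartments are the copies of $\RR^N$ given by bases \cite{KL}. The filtrations with all weights in $[0,1]$ form a closed convex subset.

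Now let $W$ be a subspace of an arbitrary vector space $V$. Consider the decreasing left continuous families $(V^t)_{0<t\le1}$ that consist of finitely many subspaces, all at finite distance from $W$. Suppose that $W_-\le W\le W_+$ and $\dim W_+/W_-<\infty$. The families with $W_-\le V^t\le W_+$ for all $t$ are the points of $\mathcal B(W_+/W_-)$ with weights in $[0,1]$. Enlarging $W_+$ adds weights equal to $0$, and shrinking $W_-$ adds weights equal to $1$, so neither changes distances. Let $Y_W$ be the completion of this directed union. It is a limit of buildings, and every $g\in GL(V)$ with $\dist(W,gW)<\infty$ acts on it by an isometry.

A subspace $W'$ at finite distance from $W$ defines a constant family $y_{W'}\in Y_W$, whose weights are $0$ and $1$. We have
\begin{equation}\label{eq:sqrt}
d(y_W,y_{W'})^2=\dist(W,W').
\end{equation}

\begin{lem}\label{lem:round}
Suppose that $\Gamma$ acts linearly on $V$, that $\dist(W,sW)<\infty$ for all $s\in S$, and that $z\in Y_W$ is fixed by $\Gamma$. Then there is an invariant subspace $U\le V$ with $\dist(U,W)\le9\,(d(z,y_W)+1)^2$.
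\end{lem}

\begin{proof}
Put $L=d(z,y_W)+1$ and $\eta=1/(200L^2)$. Choose a family $y=(V^t)$ with $d(y,z)<\eta$. Then $d(y,y_W)\le L$, and $d(y,sy)<2\eta$ for all $s\in S$.

Computing $d(y,y_W)$ in a common basis shows that at most $16L^2$ weights of $y$ lie in $[\frac14,\frac34]$. Since $4\eta\cdot16L^2<\frac13$, some $t\in[\frac13,\frac23]$ is at distance more than $2\eta$ from all weights of $y$. Put $U=V^t$.

In a common basis for $y$ and $sy$, corresponding weights differ by less than $2\eta$, so they lie on the same side of $t$. Hence $sU=U$. In a common basis for $y$ and $y_W$, each basis vector belonging to exactly one of $U$ and $W$ contributes at least $\frac19$ to $d(y,y_W)^2$. Hence $\dist(U,W)\le9L^2$.
\end{proof}

\subsection{Harmonic maps}

We use the theory of Korevaar and Schoen \cite{KS}. A $W^{1,2}$ map $u$ from a Riemannian domain $\Omega$ to a complete CAT(0) space has an integrable, nonnegative symmetric \emph{pullback tensor} $\pi_u$. Its energy density is $|\nabla u|^2=\tr\pi_u$, and its energy $E(u)$ is the integral of this density. If $u$ is locally Lipschitz, then $|u_*\xi|=\pi_u(\xi,\xi)^{1/2}$ is almost everywhere the metric derivative of $u$ along the vector field $\xi$. A map is \emph{harmonic} if it locally minimizes energy. We need the following facts from \cite[Sections 1.6 and 2.2--2.4]{KS}.

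\begin{itemize}
\item[(H1)] Energy is lower semicontinuous under $L^2$ convergence. Composing with a $1$-Lipschitz map does not increase $\pi_u$.
\item[(H2)] The pointwise midpoint $w$ of $u$ and $v$ satisfies
\[
E(w)\le\tfrac12E(u)+\tfrac12E(v)-\tfrac14\int|\nabla d(u,v)|^2 .
\]
\item[(H3)] The Dirichlet problem on a ball has a unique energy minimizing solution. Harmonic maps are locally Lipschitz, and the squared distance between two harmonic maps is weakly subharmonic.
\end{itemize}

The nearest point projection to a closed convex subset is $1$-Lipschitz. So a harmonic map into such a subset is also harmonic into the ambient space.

Let $u$ be a harmonic map into a Euclidean building. A point is \emph{regular} if $u$ maps a neighborhood of it into an apartment. Near such a point $u$ is a smooth harmonic map into a Euclidean space. The remaining points form the closed \emph{singular set} $\Sigma$.

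\begin{thm*}[Regularity]
Let $u$ be a harmonic map from a Riemannian domain $\Omega$ into a complete Euclidean building. Then $\Sigma$ has Hausdorff dimension at most $\dim\Omega-2$. For every compact subdomain $\Omega_1\subset\Omega$ there are Lipschitz functions $0\le\zeta_m\le1$, each vanishing near $\Sigma\cap\Omega_1$, such that $\zeta_m\to1$ outside $\Sigma$ and
\[
\int_{\Omega_1}|\nabla\nabla u|\,|\nabla\zeta_m|\longrightarrow0 .
\]
\end{thm*}

This is due to Gromov and Schoen \cite[Theorem 6.4]{GS} for locally finite buildings, and to Breiner, Dees and Mese \cite{BDM} in general.

\subsection{Matsushima's formula}

Let $X$ be the symmetric space of $G$, with the metric given by the Killing form $B$, so that $\operatorname{Ric}=-\frac12g$. We work in orthonormal frames and sum over repeated indices. We write $f_i$ and $f_{ij}$ for covariant derivatives of a function $f$.

Let $Q$ be a parallel $4$-tensor on $X$ that is skew in its first two and in its last two indices. For a symmetric $2$-tensor $\pi$ put
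\[
D_Q\pi=\nabla_i\nabla_l\,(Q_{ijkl}\pi_{jk}).
\]
The two skew symmetries give
\begin{equation}\label{eq:DQ}
D_Q(df\otimes df)=\nabla_i(Q_{ijkl}f_{jl}f_k)
=Q_{ijkl}f_{ik}f_{jl}+\tfrac12Q_{ijkl}\,f_k\,[\nabla_i,\nabla_j]f_l .
\end{equation}
For $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$ this is Bochner's formula
\begin{equation}\label{eq:bochner}
D_I(df\otimes df)=(\Delta f)^2-|\nabla^2f|^2+\tfrac12|df|^2 .
\end{equation}
The following algebraic fact goes back to Matsushima \cite{Ma} and Kaneyuki--Nagano \cite{KN}. For this formulation see \cite{MSY,Pa}.

\begin{thm*}[Matsushima tensor]
Let $X$ be an irreducible symmetric space of noncompact type, other than a real or complex hyperbolic space, with curvature tensor $R$. There is a parallel tensor $Q$, with the symmetries of a curvature tensor, such that $\langle Q,R\rangle=0$ and the quadratic form $h\mapsto Q_{ijkl}h_{ik}h_{jl}$ is positive definite on traceless symmetric tensors.
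\end{thm*}

\begin{rem}
For $SL_N(\RR)/SO(N)$ one can take $Q=P-\frac{N+2}{4N}I$, where $P_{ijkl}=-B([e_i,e_j],[e_k,e_l])$. The coefficient makes $Q$ orthogonal to $R$. Comparing Casimir eigenvalues of $SO(N)$ gives $P_{ijkl}h_{ik}h_{jl}\ge-\frac1N|h|^2$. So the form is at least $\frac{N-2}{4N}|h|^2$ on traceless tensors.
\end{rem}

\begin{lem}\label{lem:mats}
There are a parallel tensor $Q$ on the symmetric space $X$ of $G$ and a constant $A>0$ such that every smooth function $f$ on an open subset of $X$ satisfies
\[
|df|^2\le A(\Delta f)^2+D_Q(df\otimes df).
\]
\end{lem}

\begin{proof}
Suppose first that $X$ is irreducible, and let $Q'$ be a Matsushima tensor. The last term in \eqref{eq:DQ} is a parallel quadratic form in $df$, and hence a multiple of $|df|^2$. Its trace is a multiple of $\langle Q',R\rangle$, so it vanishes. After rescaling $Q'$, positive definiteness gives
\[
D_{Q'}(df\otimes df)\ge|\nabla^2f|^2-b(\Delta f)^2
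\]
for some $b>0$. Adding \eqref{eq:bochner} proves the claim with $Q=2(Q'+I)$ and $A=2b$.

In general, let $X_\alpha$ be the irreducible factors, with metrics $g^\alpha$ and Laplacians $\Delta_\alpha$. Summing over the factors gives the inequality with $\sum_\alpha(\Delta_\alpha f)^2$ in place of $(\Delta f)^2$. For $\alpha<\beta$ put
\[
Q^{\alpha\beta}_{ijkl}=g^\alpha_{ik}g^\beta_{jl}+g^\beta_{ik}g^\alpha_{jl}-g^\alpha_{il}g^\beta_{jk}-g^\beta_{il}g^\alpha_{jk}.
\]
Derivatives along different factors commute, so \eqref{eq:DQ} gives
\[
D_{Q^{\alpha\beta}}(df\otimes df)=2\,\Delta_\alpha f\,\Delta_\beta f-2|\nabla^\alpha\nabla^\beta f|^2 .
\]
Therefore $\sum_\alpha(\Delta_\alpha f)^2\le(\Delta f)^2-\sum_{\alpha<\beta}D_{Q^{\alpha\beta}}(df\otimes df)$, and the lemma follows.
\end{proof}

\subsection{Lattices}\label{sub:lattices}

In this subsection $\Gamma$ is torsion-free, and $M=\Gamma\backslash X$. Fix $o\in X$. Fix also a smooth kernel $\kappa(x,x')\ge0$ that depends only on $d(x,x')$, vanishes for $d(x,x')\ge1$, and has integral $1$ in each variable.

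Convolving the indicator function of $\Gamma B(o,j)$ with $\kappa$ gives functions $\chi_j\in C_c^\infty(M)$ with $0\le\chi_j\le1$. Their first and second derivatives are bounded uniformly in $j$, and on any given compact set $\chi_j=1$ for large $j$.

We need the square integrability of lattices, see \cite{Sh}, in the following form. There is a locally finite Borel fundamental domain $\mathcal D\subset X$ such that
\begin{equation}\label{eq:int}
\int_{\mathcal D}\ell(x)^2\,dx<\infty,\qquad\text{where }\ \ell(x)=\max\{|\gamma|_S: d(x,\gamma\mathcal D)\le2\}.
\end{equation}
For uniform lattices this is clear. In higher rank, take the Dirichlet domain at $o$. Every $\gamma$ in the definition of $\ell(x)$ then has $d(o,\gamma o)\le2d(o,x)+4$, so $\ell(x)=O(1+d(o,x))$ by \cite{LMR}. The volume of the complement of the ball of radius $j$ in $M$ decays exponentially in $j$ \cite{KM}, which gives \eqref{eq:int}. In rank one, take the union of a bounded set and the standard cusp domains. Measure the depth $t$ in a cusp with the curvature rescaled to lie in $[-4,-1]$. Then $\ell=O(e^{2t})$, while the volume element is $e^{-ht}dt$, with $h=4n+2$ for $Sp(n,1)$ and $h=22$ for $F_4^{-20}$. Since $h>4$, \eqref{eq:int} holds.

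For an equivariant map $f$ on $X$, we write $E(f)=\int_M|\nabla f|^2$.

\begin{lem}\label{lem:start}
There is $C_1=C_1(\Gamma,S)$ with the following property. Let $\Gamma$ act by isometries on a complete CAT(0) space $Y$, let $y\in Y$, and put $\delta=\max_{s\in S}d(y,sy)$. Then there is a locally Lipschitz equivariant map $f:X\to Y$ with
\[
E(f)\le C_1^2\delta^2,\qquad\int_{\mathcal D}d(f(x),y)^2\,dx\le C_1^2\delta^2 .
\]
\end{lem}

\begin{proof}
Let $\mu_x$ be the finitely supported probability measure
\[
\mu_x=\sum_{\gamma\in\Gamma}\Big(\int_{\gamma\mathcal D}\kappa(x,x')\,dx'\Big)\,\delta_{\gamma y},
\]
and let $f(x)$ be its barycenter. This map is equivariant.

Let $x\in\mathcal D$ and $x_1,x_2\in B(x,1)$. The measures $\mu_{x_1}$ and $\mu_{x_2}$ are supported within distance $\ell(x)\delta$ of $y$, and their total variation distance is $O(d(x_1,x_2))$. The barycenter is $1$-Lipschitz for the $1$-Wasserstein distance \cite[Theorem 6.3]{St}. So $f$ is $O(\ell(x)\delta)$-Lipschitz on $B(x,1)$, and $d(f(x),y)\le\ell(x)\delta$. Now apply \eqref{eq:int}.
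\end{proof}

\section{Fixed points on limits of buildings}

\subsection{A Bochner inequality on the cylinder}

Let $u$ be a $W^{1,2}$ map defined on an open subset $\Omega$ of $X\times\RR$, and let $t$ be the coordinate on $\RR$. We split its energy density into a horizontal and a vertical part,
\[
|\nabla u|^2=e_u+k_u,\qquad k_u=\pi_u(\partial_t,\partial_t).
\]
Below, the indices $i,j,k,l$ run over the directions of $X$, and $\Delta$ is the Laplacian of $X\times\RR$. Let $Q$ and $A$ be as in Lemma \ref{lem:mats}.

\begin{prop}\label{prop:weak}
Let $u$ be a harmonic map from $\Omega$ to a limit of buildings $Y$. Then for every nonnegative $\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:weak}
\int e_u\,\phi\ \le\ \frac A2\int k_u\,\Delta\phi+\int Q_{ijkl}\,(\pi_u)_{jk}\,\phi_{il}.
\end{equation}
\end{prop}

The inequality is linear in $\pi_u$, and its coefficients depend only on $X$. This is what allows us to pass to buildings of unbounded dimension.

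\begin{proof}
\emph{Step 1: $Y$ is a Euclidean building.} Near a regular point, $u$ is a harmonic map into some $\RR^N$. Its derivative $u_t$ is harmonic as well, and $\Delta_Xu=-u_{tt}$. Hence
\[
\Delta k_u=2|\nabla u_t|^2\ge2|u_{tt}|^2=2|\Delta_Xu|^2 .
\]
Apply Lemma \ref{lem:mats} to each coordinate of $u$ on each horizontal slice, and add the results. This gives
\begin{equation}\label{eq:pointwise}
e_u\le\frac A2\Delta k_u+D_Q\pi_u\qquad\text{on }\Omega\setminus\Sigma .
\end{equation}
The right side is the double divergence of a $2$-tensor $\Theta$, obtained from $\pi_u$ by a parallel linear map. Since $u$ is locally Lipschitz, $\Theta$ is locally bounded, and the vector field $\xi=\operatorname{div}\Theta$ satisfies $|\xi|=O(|\nabla\nabla u|)$ on compact subsets of $\Omega$. It remains to integrate by parts twice across $\Sigma$, which we do as in \cite{GS}.

Let $\zeta_m$ be given by the regularity theorem, for a compact subdomain containing the support of $\phi$. On the regular set we have $\frac12\Delta|\nabla u|^2\ge|\nabla\nabla u|^2-\frac12|\nabla u|^2$. Testing this against $\phi^2\zeta_m$ gives
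\[
\int\phi^2\zeta_m|\nabla\nabla u|^2\le\frac12\int\phi^2|\nabla u|^2+\int|\nabla u|\,|\nabla\nabla u|\,\big(2\phi\,\zeta_m|\nabla\phi|+\phi^2|\nabla\zeta_m|\big).
\]
The term with $\nabla\zeta_m$ tends to $0$, and the term with $\nabla\phi$ can be absorbed by Cauchy--Schwarz. As $\phi$ is arbitrary, Fatou's lemma shows that $|\nabla\nabla u|$, and hence $\xi$, is locally square integrable on $\Omega$.

Now test \eqref{eq:pointwise} against $\phi\zeta_m$:
\[
\int e_u\,\phi\,\zeta_m\le-\int\zeta_m\langle\xi,\nabla\phi\rangle-\int\phi\,\langle\xi,\nabla\zeta_m\rangle .
\]
The last term tends to $0$, so $\int e_u\phi\le-\int\langle\xi,\nabla\phi\rangle$ by dominated convergence.

The set $\Sigma$ has Hausdorff measure zero in codimension one. Covering it by small balls gives Lipschitz functions $0\le\eta_m\le1$ that vanish near $\Sigma\cap\operatorname{supp}\phi$, tend to $1$ almost everywhere, and satisfy $\int|\nabla\eta_m|\to0$. Since $\Theta$ is locally bounded,
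\[
-\int\eta_m\langle\xi,\nabla\phi\rangle=\int\eta_m\langle\Theta,\nabla^2\phi\rangle+O\Big(\int|\nabla\eta_m|\Big).
\]
Letting $m\to\infty$ gives \eqref{eq:weak}.

\medskip

\emph{Step 2: the general case.} By a partition of unity we may assume that $\phi$ is supported in a small ball $\Omega_0$, with closure in $\Omega$, on which $u$ minimizes energy. All energies in this step are taken over $\Omega_0$.

The set $u(\overline{\Omega_0})$ is compact. So for each $m$ it lies within distance $1/m$ of a member $Y_m$ of the directed family of convex subsets. Let $v_m$ be the composition of $u$ with the projection to $Y_m$. Let $u_m:\Omega_0\to Y_m$ be the energy minimizer with the boundary values of $v_m$. Then $u_m$ is harmonic both as a map into $Y$ and as a map into a Euclidean building. By Step 1 it satisfies \eqref{eq:weak}, so it suffices to show that $\pi_{u_m}\to\pi_u$ in $L^1$.

By (H3) and the maximum principle, $d(u_m,u)\le1/m$. By (H1),
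\[
E(u_m)\le E(v_m)\le E(u)\le\liminf_{m\to\infty}E(u_m),
\]
so $E(u_m)$ and $E(v_m)$ both tend to $E(u)$. The tensor $\pi_u-\pi_{v_m}$ is nonnegative, and the integral of its trace tends to $0$. Hence $\pi_{v_m}\to\pi_u$ in $L^1$.

Let $w_m$ be the midpoint of $u_m$ and $v_m$. By convexity of the metric, $|w_{m*}\xi|\le\frac12\big(|u_{m*}\xi|+|v_{m*}\xi|\big)$ for every vector field $\xi$. Square this inequality, sum over an orthonormal frame $(\xi_a)$, and use $E(u_m)\le E(w_m)$. We obtain
\[
\sum_a\int\big(|u_{m*}\xi_a|-|v_{m*}\xi_a|\big)^2\le2\big(E(v_m)-E(u_m)\big)\longrightarrow0 .
\]
This holds for every smooth orthonormal frame. By polarization, $\pi_{u_m}-\pi_{v_m}\to0$ in $L^1$.
\end{proof}

\subsection{Reducing the energy}

\begin{prop}\label{prop:step}
There is a constant $T$, depending only on $X$, with the following property. Let $\Gamma$ be torsion-free and act by isometries on a limit of buildings $Y$. Let $f:X\to Y$ be a locally Lipschitz equivariant map of finite energy. Then there is another such map $f'$ with
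\[
E(f')\le\tfrac14E(f),\qquad\int_Md(f,f')^2\le T^2E(f).
\]
\end{prop}

\begin{proof}
Fix $T>0$, to be chosen below. Consider the equivariant, locally $W^{1,2}$ maps $u:X\times(-1,T+1)\to Y$ with $u(x,t)=f(x)$ for $t\notin(0,T)$. We minimize their energy over $M\times(-1,T+1)$. The map $(x,t)\mapsto f(x)$ is a competitor of finite energy.

For two competitors $u$ and $v$, the function $d(u,v)$ descends to $M\times(-1,T+1)$ and vanishes for $t\notin(0,T)$. Hence
\[
\int d(u,v)^2\le T^2\int|\partial_t\,d(u,v)|^2 .
\]
By (H2), a minimizing sequence is therefore Cauchy in $L^2$, and by (H1) its limit $u$ is a minimizer. Comparison with $f$ gives
\begin{equation}\label{eq:total}
\int_{M\times(0,T)}(e_u+k_u)\le T\,E(f).
\end{equation}
Since $\Gamma$ acts freely on $X$, a modification of $u$ in a small ball extends equivariantly. So $u$ is harmonic, and hence locally Lipschitz, on $X\times(0,T)$.

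By Proposition \ref{prop:weak} and a partition of unity, \eqref{eq:weak} holds on $M\times(0,T)$. Choose $\theta\in C_c^\infty(0,T)$ such that $0\le\theta\le1$, $\theta=1$ on $[T/4,3T/4]$, and $|\theta''|\le c/T^2$, where $c$ is an absolute constant. Apply \eqref{eq:weak} to $\phi(x,t)=\chi_j(x)\theta(t)$, with $\chi_j$ as in Section \ref{sub:lattices}. By \eqref{eq:total} the tensor $\pi_u$ is integrable, so the terms containing derivatives of $\chi_j$ tend to $0$ as $j\to\infty$. We are left with
\[
\int_{T/4}^{3T/4}\!\int_Me_u\ \le\ \frac A2\int_{M\times(0,T)}k_u\,\theta''\ \le\ \frac{Ac}{2T}\,E(f).
\]
For almost every $t$, the inner integral on the left is the energy of the slice $u(\cdot,t)$. So there is $t_0\in[T/4,3T/4]$ such that $f'=u(\cdot,t_0)$ has energy at most $AcT^{-2}E(f)$. We take $T=2\sqrt{Ac}$.

Finally, the function $d(u(x,t),f(x))$ vanishes for $t\le0$, and the square of its $t$-derivative is at most $k_u$. By Cauchy--Schwarz and \eqref{eq:total},
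\[
\int_Md(f,f')^2\le T\int_{M\times(0,T)}k_u\le T^2E(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fix}]
Put $\delta=\max_{s\in S}d(y,sy)$, and assume first that $\Gamma$ is torsion-free. Let $f_0$ be the map of Lemma \ref{lem:start}, and define $f_{m+1}=f_m'$ by Proposition \ref{prop:step}. Then
\[
E(f_m)\le4^{-m}C_1^2\delta^2,\qquad\|d(f_m,f_{m+1})\|_{L^2(M)}\le2^{-m}TC_1\delta .
\]
So $f_m$ converges in $L^2$ to an equivariant map, which has zero energy by (H1). This map is almost everywhere equal to a constant $z$, and $z$ is fixed by equivariance. The triangle inequality in $L^2(\mathcal D)$ gives
\[
\vol(M)^{1/2}\,d(y,z)\le C_1\delta+2TC_1\delta .
\]

In general, Selberg's lemma gives a torsion-free normal subgroup $\Gamma_0\le\Gamma$ of finite index. Its generators move $y$ by $O(\delta)$, so it fixes a point $z_0$ at distance $O(\delta)$ from $y$. The orbit $\Gamma z_0$ is finite and lies within $O(\delta)$ of $y$. Its barycenter is the required fixed point. All implied constants depend only on $\Gamma$ and $S$.
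\end{proof}

\section{Linear property (T) and stability}

\subsection{Invariant subspaces and dimension expanders}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r=\max_{s\in S}\dist(W,sW)$. We may assume that $1\le r<\infty$. Then $\Gamma$ acts by isometries on the limit of buildings $Y_W$. By \eqref{eq:sqrt}, each generator moves $y_W$ by at most $\sqrt r$. Theorem \ref{thm:fix} gives a fixed point within distance $C_0\sqrt r$ of $y_W$. Lemma \ref{lem:round} then gives an invariant subspace $U$ with
\[
\dist(U,W)\le9\,(C_0\sqrt r+1)^2\le9\,(C_0+1)^2\,r .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Let $W$ be a finite dimensional subspace with $\dist(U,W)\ge\dim W$ for every invariant subspace $U$. By Theorem \ref{thm:main}, some $s\in S$ satisfies
\[
\dim(W+sW)=\dim W+\tfrac12\dist(W,sW)\ge(1+\eps)\dim W .
\]
The hypothesis on $W$ holds in the situation of (1). It also holds for every finite dimensional $W$ in a module with no nonzero finite dimensional submodule.

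For (2), let $V$ be finitely generated and infinite dimensional, and let $V_0$ be the sum of its finite dimensional submodules. Then $V_0\ne V$. We claim that $V/V_0$ has no nonzero finite dimensional submodule. Lift such a submodule to a finite dimensional subspace $U_0\le V$. There is a finite dimensional submodule $U_1\le V_0$ with $sU_0\le U_0+U_1$ for all $s\in S$. So $U_0+U_1$ is a finite dimensional submodule, and $U_0\le V_0$. This proves the claim. Hence \eqref{eq:exp} holds for all finite dimensional subspaces of $V/V_0$. This quotient, and therefore $V$, grows at rate at least $1+\eps$.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
(\ref{it:comp}) Put $W=F^n$. The hypothesis gives $\dist(W,\rho(s)W)\le2r$, so there is an invariant subspace $U$ with $\dist(U,W)\le2Cr$. Let $W_1$ be a complement of $U\cap W$ in $W$. Let $\psi$ act on $U+W=U\oplus W_1$ by $\rho$ on $U$ and trivially on $W_1$. Extend the standard basis of $W$ to a basis of $U+W$, whose size $m$ is at most $n+2Cr$. Then $\widehat{\ph(s)}$ and $\widehat{\psi(s)}$ agree on
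\[
\{w\in U\cap W:\ \ph(s)w=\rho(s)w\},
\]
which has codimension at most $2Cr+r$ in $U+W$.

(\ref{it:rig}) Let $W$ be the diagonal in the representation $\psi_1\oplus\psi_2$. For every $\gamma\in\Gamma$,
\[
\dist(W,\gamma W)=2\rank(\psi_1(\gamma)-\psi_2(\gamma)).
\]
So there is an invariant subspace $U$ with $\dist(U,W)\le2Cr$. The triangle inequality gives $\dist(W,\gamma W)\le4Cr$, which is the first claim.

Suppose now that $\psi_1$ is irreducible and $2Cr<n$. The subrepresentation $U\cap(F^n\oplus0)$ meets $W$ trivially, so its dimension is at most $\dist(U,W)<n$. Hence it is zero, and $U$ embeds in $\psi_2$. Also $U\cap W\ne0$, so $U$ projects onto $\psi_1$. Comparing dimensions shows that both projections are isomorphisms.

(\ref{it:inst}) We first note that $\Gamma$ has irreducible representations over $F$ of arbitrarily large finite dimension. Since $\Gamma$ is finitely generated, linear and not virtually solvable, strong approximation \cite[Window 9]{LuS} gives a finite index subgroup that maps onto finite simple groups of Lie type in arbitrarily large characteristic $p$. For $p\ne\operatorname{char}F$, the dimensions of the nontrivial irreducible representations of these groups over $F$ tend to infinity with $p$ \cite{LS}. Induce such a representation to $\Gamma$ and take an irreducible quotient. By Frobenius reciprocity its dimension is at least as large.

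Let $\rho$ be an irreducible representation of dimension $n+1\ge2$. The upper left $n\times n$ corner of $\rho(\gamma)$ has rank at least $n-1$. So it differs by a matrix of rank at most one from some $\ph(\gamma)\in GL_n(F)$. Then
\[
\rank\big(\rho(\gamma)-\ph(\gamma)\oplus1\big)\le3\qquad\forall\gamma\in\Gamma,
\]
and it follows that $\rank(\ph(\gamma_1\gamma_2)-\ph(\gamma_1)\ph(\gamma_2))\le9$.

Let $\psi:\Gamma\to GL_n(F)$ be a representation, and put $r=\max_{s\in S}\rank(\ph(s)-\psi(s))$. The representation $\psi\oplus1$ is reducible, and on the generators it differs from $\rho$ in rank at most $r+3$. By (\ref{it:rig}), $2C(r+3)\ge n+1$.
\end{proof}

\subsection{Remarks}\label{sub:remarks}

When $F$ is finite, the buildings $\mathcal B(E)$ of Section \ref{sub:filt} are locally finite, and Theorem \ref{thm:main} needs only the original regularity theorem of Gromov and Schoen. For finite dimensional representations over algebraically closed fields, the theorem already follows from this case by the Lefschetz principle. Indeed, $\Gamma$ is finitely presented and $C$ does not depend on the field.

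By Theorem \ref{thm:stab}(\ref{it:comp}), $\Gamma$ is pointwise flexibly stable if and only if every sufficiently accurate almost representation agrees, up to small rank, with the restriction of the generators to a subspace of some representation, possibly of infinite dimension. We do not know whether this holds. Our method also says nothing about irreducible higher rank lattices without property (T), such as $SL_2(\ZZ[\sqrt2])$.

\end{document}
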